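# A Ruzsa–Szemerédi theorem for every even girth, and hypergraphs of girth five

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $k\ge2$ and $r\ge3$, we prove that an $n$-vertex $r$-uniform hypergraph of girth at least $2k+2$ has $O(n^{1+1/k}/(\log n)^{c})$ edges, where $c=c(k)>0$. The bound $o(n^{1+1/k})$ was known for $k=1$ (Ruzsa and Szemerédi) and $k=2$ (Conlon, Fox, Sudakov and Zhao). We deduce our bound from a removal lemma for $C_{2k}$-free graphs that holds for every $k$ and needs no pseudorandomness hypothesis. We also construct, for every $r$, hypergraphs of uniformity $r$ and girth at least five with $n^{3/2-o(1)}$ edges. This exponent is optimal and was previously established only for $r\le6$.

## 1. Introduction

Imolay, Karl, Nagy and Váli [9] introduced the *multicolor Turán number* $\mathrm{ex}_F(n,G)$. It is the largest number of edge-disjoint copies of $F$ on $n$ vertices, each given its own colour, that form no multicolor copy of $G$. Here *multicolor* means that all edges have different colours. We use the same notation for a family of forbidden graphs. They determined when this function is quadratic. Their motivating examples were the Ruzsa–Szemerédi $(6,3)$-theorem and Turán problems for linear hypergraphs. We study the subquadratic range, for forbidden cycles.

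A *Berge cycle* of length $j\ge2$ consists of distinct vertices $v_1,\dots,v_j$ and distinct hyperedges $e_1,\dots,e_j$ with $v_i\in e_i\cap e_{i+1}$, indices modulo $j$. The *girth* is the length of a shortest Berge cycle. Let $h_r(n,g)$ be the largest number of edges in an $n$-vertex $r$-uniform hypergraph of girth greater than $g$. Thus
$$h_r(n,g)=\mathrm{ex}_{K_r}(n,\{C_3,\dots,C_g\}).$$
A $C_{2k}$-free graph has $O(n^{1+1/k})$ edges, by the Bondy–Simonovits theorem [3]. Choosing one pair from each hyperedge therefore gives
$$h_r(n,2k+1)\le h_r(n,2k)=O(n^{1+1/k}).$$
For graphs, generalized polygons show that this order is attained when $k=2,3,5$.

### Previous results

**Upper bounds.** Let $r\ge3$. Ruzsa and Szemerédi [15] proved $h_r(n,3)=o(n^2)$. Conlon, Fox, Sudakov and Zhao [5] proved $h_r(n,5)=o(n^{3/2})$, by developing a removal lemma for graphs with few 4-cycles. To our knowledge, no improvement on the order $n^{1+1/k}$ was known for any $k\ge3$.

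Conlon's 2026 survey [4] poses the problem of extending the method of [5] to $C_{2k}$-free graphs with $k\ge3$. Pascadi [13] and N. Zhang [19] proved removal lemmas for longer odd cycles under an additional "dense pairs" hypothesis. That hypothesis is not known to follow from $C_{2k}$-freeness when $k\ge3$.

**Lower bounds.** Lazebnik and Verstraëte [11] proved $h_3(n,4)\sim n^{3/2}/6$ and conjectured that $h_r(n,4)=\Theta(n^{3/2})$ for every $r$. The bound $h_r(n,4)\ge n^{3/2-o(1)}$ was asserted in [17] and used in several later papers. Haymaker, Tait and Timmons [8] showed that the proposed argument has a gap. They proved the bound for $r=4,5,6$ (see also [1] for $r=5$) and obtained $\Omega(n^{10/7})$ for general $r$.

### New results

**Theorem 1.** For every $k\ge2$ there is $c>0$ such that every $n$-vertex $C_{2k+1}$-free graph can be made triangle-free by deleting $O_k(n^{1+1/k}/(\log n)^c)$ edges. Consequently, for every $r\ge3$,
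$$h_r(n,2k+1)=O_k\!\left(\frac{n^{1+1/k}}{(\log n)^c}\right).$$

Even for $k=2$ this strengthens [5], whose proof relies on the dense removal lemma and has tower-type dependencies. Theorem 1 follows from a sparse removal lemma.

**Theorem 2.** Fix $k\ge2$, $b\ge1$, and odd integers $\ell\ge3$ and $m\ge2k+1$ with $m-\ell\ge k-2$. For every $0<\varepsilon\le1/2$ there are $\delta>0$ and $n_0$ with the following property.

Let $G$ be a union of $b$ $C_{2k}$-free graphs on the same $n\ge n_0$ vertices. If $G$ contains at least $\varepsilon n^{1+1/k}$ edge-disjoint copies of $C_\ell$, then it contains at least $\delta n^{m/k}$ copies of $C_m$. Given any edge-colouring that uses each colour at most $b$ times, these copies of $C_m$ can be chosen multicolor.

If $m-\ell\ge k$, one may take $\delta=\varepsilon^C$ and $n_0=\exp(\varepsilon^{-C})$, where $C=C(k,b,\ell,m)$.

In particular, *a $C_{2k}$-free graph with $o(n^{2+1/k})$ copies of $C_{2k+1}$ can be cleared of all odd cycles of length at most $k+3$ by deleting $o(n^{1+1/k})$ edges.* For $k=2$ this is the removal lemma of [5] for $C_4$-free graphs. For $k=3$ it removes all triangles and pentagons. Conlon's Problem 4.7 in [4] asks to remove the 7-cycles themselves, and we do not prove that.

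Our third theorem determines the exponent for girth five in every uniformity.

**Theorem 3.** For every $r\ge2$,
$$h_r(n,4)\ge n^{3/2}\exp\bigl(-O_r(\sqrt{\log n})\bigr).$$

These results have the following consequences for multicolor Turán numbers.

**Corollary 4.** Let $F$ be a graph with at least one edge.

1. $\mathrm{ex}_F(n,C_4)=n^{3/2-o(1)}$.
2. Suppose $F$ contains an odd cycle $C_\ell$. If $k\ge2$ and $m\ge\max(2k+1,\ell+k-2)$ is odd, then $\mathrm{ex}_F(n,\{C_{2k},C_m\})=o(n^{1+1/k})$.

The method also improves the sphere-packing bound for nonbinary linear codes of every fixed even distance. The case of distance six and odd $q\ge7$ appears in [8].

**Corollary 5.** Fix $k\ge2$ and a prime power $q\ge3$. A linear code in $\mathbb F_q^N$ of minimum distance at least $2k+2$ has $o(q^N/N^k)$ codewords.

### Method

The approach of [5] models a sparse graph by a bounded weighted graph. This requires that few edges lie in unusually dense pairs of a partition. We allow the model to be unbounded.

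Section 3 shows that the eigenvalues of the model have bounded $2\lceil k/2\rceil$-th power sum, although for the original graph we control only the $2k$-th. Section 2 proves a removal theorem that needs only such a power-sum bound. Section 4 combines the two. Section 5 proves Theorem 3 and is independent of the rest.

We write $\|M\|_{S_p}$ for the Schatten norm, the $\ell^p$ norm of the singular values. We use its triangle inequality and the following form of Hölder's inequality.

> **(H)** Suppose that in a product of operators, $2t$ factors have $S_{2t}$-norm at most $K^{1/(2t)}$, one further factor has operator norm at most $\eta$, and all others have operator norm at most $1$. Then the trace of the product has absolute value at most $K\eta$.

## 2. Closed walks in Markov chains

Let $P$ be a transition matrix on a finite set $\Omega$, reversible with respect to a probability measure $\pi$ of full support. It is a self-adjoint contraction on $L^2(\pi)$. In this section, inner products and $L^2$ norms refer to $\pi$ or $\pi\times\pi$.

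Call a random sequence $(X_0,\dots,X_j)$ *admissible* if
$$\Pr(X_{i-1}=x,\ X_i=y)=\pi(x)P(x,y)\qquad(1\le i\le j).$$
The sequence need not be Markov. Call $P$ *$\ell$-cyclic* if there is an admissible sequence $(X_0,\dots,X_\ell)$ with $X_\ell=X_0$. For example, simple random walk on an edge-disjoint union of $\ell$-cycles is $\ell$-cyclic.

**Theorem 6.** Let $\ell\ge3$ and $t\ge1$. Suppose $P$ is $\ell$-cyclic and $\operatorname{tr}P^{2t}\le K$. Then:

**(a)** $\operatorname{tr}P^{\ell+2t}\ge K^{2-\ell}$.

**(b)** $\operatorname{tr}P^{\ell+2t-2}\ge\beta$ for some $\beta=\beta(\ell,t,K)>0$.

Part (a) is an entropy version of the dense asymmetric removal arguments of Gishboliner, Shapira and Wigderson [7] and Mubayi and Solymosi [12]. A version of (b) for graphs with $\ell=3$ and $t=2$ appears in [18, Proposition 4]. Our proof of (b) uses a spectral regularity decomposition, as in [16].

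**Lemma 7.** Let $(X_0,\dots,X_j)$ be admissible, with $j\ge1$. Let $W\ge0$ be a random variable on the same finite probability space, with $\mathbb EW=1$, and put $I=\mathbb E[W\log W]$. If $f\ge0$ and $f(X_0)f(X_j)>0$ whenever $W>0$, then
$$\log\langle f,P^jf\rangle\ge\mathbb E\bigl[W\log\bigl(f(X_0)f(X_j)\bigr)\bigr]-jI.$$

*Proof.* Reweight the probability space by $W$. Let $\mu$ be the law of the inhomogeneous Markov chain whose consecutive pairs have the same marginals as the reweighted sequence. Let $\rho$ be the law of the stationary $j$-step walk of $P$. Since both laws are Markov, their relative entropy satisfies
$$\mathrm{KL}(\mu\|\rho)=\sum_{i=1}^j\mathrm{KL}(\mu_{i-1,i}\|\rho_{i-1,i})-\sum_{i=1}^{j-1}\mathrm{KL}(\mu_i\|\pi).$$
Taking marginals does not increase relative entropy. By admissibility, each term of the first sum is therefore at most $I$, so $\mathrm{KL}(\mu\|\rho)\le jI$. Now apply Jensen's inequality in the form
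$$\log\mathbb E_\rho\Phi\ge\mathbb E_\mu\log\Phi-\mathrm{KL}(\mu\|\rho)$$
to $\Phi=f(x_0)f(x_j)$. ∎

*Proof of Theorem 6.* Note that $K\ge1$. Let $(\varphi_i)$ be an orthonormal eigenbasis of $P$, with eigenvalues $\lambda_i$. Put
$$g(u,x)=g_u(x)=\frac{P^t(u,x)}{\pi(x)}=\sum_i\lambda_i^t\varphi_i(u)\varphi_i(x).$$
Then $g\ge0$, each $g_u$ has mean $1$, and
$$\|g\|_2^2=\operatorname{tr}P^{2t}\le K,\qquad \mathbb E_{u\sim\pi}\langle g_u,P^jg_u\rangle=\operatorname{tr}P^{j+2t}.\tag{1}$$
Fix an admissible sequence with $X_\ell=X_0$.

**(a)** Put $I_u=\mathbb E_\pi[g_u\log g_u]$. Lemma 7, with $W=g_u(X_0)$ and $f=g_u$, gives
$$\langle g_u,P^\ell g_u\rangle\ge e^{(2-\ell)I_u}.$$
By Jensen's inequality, $\mathbb E_uI_u\le\log\|g\|_2^2\le\log K$. Averaging over $u$, and using convexity and (1), proves (a).

**(b)** *Step 1: decomposing the kernel.* Put $\xi=1/(1500\sqrt K)$. For $0<\eta\le1$, choose $N(\eta)$ so that the Euclidean ball of radius $\sqrt{10K}$ in dimension $\lfloor K\eta^{-2t}\rfloor$ can be partitioned into $N(\eta)$ sets of diameter at most $\xi$. Define
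$$\eta_0=1,\qquad\eta_{j+1}=\min\left\{\frac{\eta_j}2,\ \frac{(2N(\eta_j))^{1-\ell}}{1500K}\right\}.$$
By pigeonhole, some $j<\lceil K/\xi^2\rceil$ satisfies
$$\sum_{\eta_{j+1}<|\lambda_i|\le\eta_j}\lambda_i^{2t}\le\xi^2.$$
Write $\eta=\eta_j$, $\eta'=\eta_{j+1}$ and $N=N(\eta)$. Then $N$ is bounded in terms of $\ell,t,K$.

Split the spectral expansion as $g=g^{(1)}+g^{(2)}+g^{(3)}$, according to whether $|\lambda_i|>\eta$, $\eta'<|\lambda_i|\le\eta$, or $|\lambda_i|\le\eta'$. Put $\tilde g=g^{(1)}+g^{(2)}$.

Call $u$ *exceptional* if $\|g^{(1)}_u\|_2^2>10K$. The exceptional states have measure at most $1/10$. The kernel $g^{(1)}$ has rank at most $K\eta^{-2t}$. We can therefore partition the other states into at most $N$ nonempty classes $Z$ such that $\|g^{(1)}_u-g^{(1)}_{u'}\|_2\le\xi$ within each class.

Let $\mathbb E_Z$ denote averaging over $u\sim\pi$ conditioned on $u\in Z$, and put $f_Z=\mathbb E_Zg_u$. For $u\in Z$,
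$$\tilde g_u-f_Z=\bigl(g^{(1)}_u-\mathbb E_Zg^{(1)}_u\bigr)+\bigl(g^{(2)}_u-\mathbb E_Zg^{(2)}_u\bigr)-\mathbb E_Zg^{(3)}_u.$$
We have $\|g^{(2)}\|_2\le\xi$. The operator with kernel $g^{(3)}$ has norm at most $\eta'$, and applying it to $1_Z$ shows that $\pi(Z)\|\mathbb E_Zg^{(3)}_u\|_2^2\le\eta'^2$. Hence
$$\Bigl(\sum_Z\pi(Z)\,\mathbb E_Z\|\tilde g_u-f_Z\|_2^2\Bigr)^{1/2}\le2\xi+\sqrt N\eta'\le3\xi.\tag{2}$$

*Step 2: finding a good class.* Let $S_Z$ be the set of $x\in\Omega$ satisfying
$$f_Z(x)\ge\frac1{10}\qquad\text{and}\qquad\mathbb E_Z\bigl(\tilde g(u,x)-f_Z(x)\bigr)^2\le\frac1{2500}.\tag{3}$$
Sample $(u,x)$ with density $g$ relative to $\pi\times\pi$. The probability that $u$ lies in a class $Z$ for which $x$ fails the first condition is
$$\sum_Z\pi(Z)\sum_{x:\,f_Z(x)<1/10}\pi(x)f_Z(x)\le\frac1{10}.$$
By (2), the pairs $(u,x)$ for which the class of $u$ and the state $x$ fail the second condition have $(\pi\times\pi)$-measure at most $(150\xi)^2$. By Cauchy–Schwarz, their probability under $g$ is at most $150\xi\sqrt K=1/10$.

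Now obtain $Y$ by running the chain for $t-1$ steps from $X_0$, using fresh randomness. By reversibility, both $(Y,X_1)$ and $(Y,X_{\ell-1})$ have density $g$. So with probability at least $1-\frac1{10}-\frac4{10}=\frac12$, the state $Y$ lies in a class $Z$ with $X_1,X_{\ell-1}\in S_Z$.

Fix a class $Z$ for which this event has probability $q\ge1/(2N)$, and write $S=S_Z$. Then $\pi(Z)\ge q$. Apply Lemma 7 to $(X_1,\dots,X_{\ell-1})$, taking $f=1_S$ and taking $W$ to be the indicator of the event divided by $q$. This gives
$$\langle1_S,P^{\ell-2}1_S\rangle\ge q^{\ell-2}.\tag{4}$$

*Step 3: counting.* For a kernel $a$, define
$$\Lambda(a)=\sum_{u\in Z}\ \sum_{x,y\in S}\pi(u)\pi(x)P^{\ell-2}(x,y)\,a(u,x)\,a(u,y).$$
By (1) and nonnegativity, $\Lambda(g)\le\operatorname{tr}P^{\ell+2t-2}$.

For $x\in S$, condition (3) shows that $\tilde g(u,x)/f_Z(x)-1$ has root mean square at most $1/5$ on $Z$. Thus, for $x,y\in S$,
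$$\mathbb E_Z\bigl[\tilde g(u,x)\tilde g(u,y)\bigr]\ge f_Z(x)f_Z(y)\Bigl(1-\frac25-\frac1{25}\Bigr)\ge\frac1{200}.$$
Together with (4), this gives $\Lambda(\tilde g)\ge(2N)^{1-\ell}/200$.

Write $M_Z,M_S$ for multiplication by $1_Z,1_S$. Then
$$\Lambda(g)=\operatorname{tr}\bigl(M_ZP^tM_SP^{\ell-2}M_SP^t\bigr).$$
Let $P'$ be the spectral part of $P$ with $|\lambda_i|\le\eta'$. We obtain $\Lambda(\tilde g)$ by replacing both displayed factors $P^t$ with $P^{t-1}(P-P')$. Replace them one at a time. Each error term contains one factor $P'$ and $2t+\ell-3\ge2t$ factors equal to $P$ or $P-P'$. By (H), $|\Lambda(g)-\Lambda(\tilde g)|\le2K\eta'$. Therefore
$$\operatorname{tr}P^{\ell+2t-2}\ge\frac{(2N)^{1-\ell}}{200}-2K\eta'\ge\frac{(2N)^{1-\ell}}{400}.\qquad∎$$

## 3. A model for graphs without $C_{2k}$

In Sections 3 and 4, constants may depend on $k,b,\ell,m$. Put
$$s=\lceil k/2\rceil,\qquad\theta=\frac1{3k^2}.$$
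Throughout this section, $G$ is an $n$-vertex union of $b$ $C_{2k}$-free graphs, which we may take to be edge-disjoint. Its maximum degree is at most an integer $D\ge n^{1/k}$. Let $T$ be its adjacency matrix divided by $D$, so that $\|T\|_{\mathrm{op}}\le1$. Vectors now carry the standard Euclidean inner product.

The first lemma is a variant of Janzer's estimates for degenerate cycles [10].

**Lemma 8.** We have $\operatorname{tr}T^{2k}=O(1)$. If $m\ge2k+1$ and each colour is used on at most $b$ edges, then all but $O(D^{m-1/2})$ closed $m$-walks traverse a multicolor $C_m$.

*Proof.* For an orthonormal eigenbasis of $T$, put $\mu_i(v)=\sum_a|\lambda_a|^i\varphi_a(v)^2$. These are the absolute moments of a probability measure, so they are log-convex in $i$. Also $\mu_2(v)\le1/D$. For $2\le i\le j-2$ it follows that
$$(T^i)_{vv}(T^{j-i})_{vv}\le\mu_2(v)\mu_{j-2}(v)\le\mu_{j-2}(v)/D.$$
Summing over $v$ and over pairs of positions gives
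$$D^{-j}\,\#\{\text{closed $j$-walks with a repeated vertex}\}\le j^2D^{-1}\operatorname{tr}|T|^{j-2}.\tag{5}$$
If $G$ is $C_{2k}$-free, every closed $2k$-walk repeats a vertex. By (5) and Hölder's inequality,
$$\operatorname{tr}T^{2k}\le4k^2D^{-1}n^{1/k}(\operatorname{tr}T^{2k})^{1-1/k}.$$
Thus $\|T\|_{S_{2k}}\le2k$. In general, the triangle inequality gives $\|T\|_{S_{2k}}\le2kb$. Consequently
$$\operatorname{tr}|T|^{m-2}\le\operatorname{tr}|T|^{2k-1}=O(n^{1/(2k)})=O(D^{1/2}).\tag{6}$$
By (5), only $O(D^{m-1/2})$ closed $m$-walks repeat a vertex.

It remains to count repeated colours. Fix two edge positions in the walk, separated by segments of lengths $i,j\ge0$ with $i+j=m-2$. The number of closed walks having the same colour in these positions is
$$D^{m-2}\sum(T^i)_{v'w}(T^j)_{w'v},$$
where the sum is over pairs of directed edges $vv',ww'$ of the same colour. By Cauchy–Schwarz and Jensen's inequality,
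$$(T^i)_{xy}\le\bigl(\mu_{m-2}(x)\mu_{m-2}(y)\bigr)^{i/(2m-4)}.$$
Each summand is therefore at most a weighted geometric mean of the values of $\mu_{m-2}$ at $v,v',w,w'$, and hence at most their sum. A given vertex has a given role in at most $2bD$ summands. The count is thus at most $8bD^{m-1}\operatorname{tr}|T|^{m-2}$, and (6) completes the proof. ∎

The next proof separates light and heavy paths, in the spirit of [6].

**Lemma 9.** If $G$ is $C_{2k}$-free, then every vertex set $U$ satisfies
$$\langle1_U,T^{2s}1_U\rangle=O\bigl(|U|^2/n+n^{1-\theta}\bigr).$$

*Proof.* For $2\le j\le k$, call a pair of distinct vertices *$j$-heavy* if it is joined by $2k$ internally disjoint paths of length $j$. Call a path of length $j$ *heavy* if its ends are $j$-heavy, and call a path *light* if none of its subpaths, including itself, is heavy. No pair is $k$-heavy.

*Any two vertices are joined by $O(1)$ light paths of length $j\le k$.* We use induction on $j$, the case $j=1$ being clear. If a light $j$-path joins $x$ and $y$, the pair is not $j$-heavy. A maximal family of internally disjoint $j$-paths then supplies a set of fewer than $2k^2$ vertices that meets the interior of every $j$-path from $x$ to $y$. Split each light path at such a vertex and apply induction.

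*For $2\le j<k$, there are $O(nD^{j-1/(3k)})$ heavy paths of length $j$.* Write $k=aj+i$ with $0\le i<j$, and put $i'=\max(i,1)$. Fix a vertex $v$. Let $\mathcal L$ and $\mathcal R$ be the sets of paths starting at $v$ of lengths $i'$ and $j-i'$. Pad them with dummy elements to sizes $D^{i'}$ and $D^{j-i'}$. Join an element of $\mathcal L$ to one of $\mathcal R$ if neither is a dummy and their last vertices are $j$-heavy. Let $p_v$ be the density of this bipartite graph. The number of heavy $j$-paths is at most $D^j\sum_vp_v$.

Sample $M=\lceil D^{1/3}\rceil$ elements from each side, independently and uniformly. A sample contains a given vertex other than $v$ with probability at most $k/D$. So, with probability $1-O(M^2/D)$, the sampled paths are pairwise disjoint apart from $v$.

In that event the sampled bipartite graph contains no $K_{k,k}$. Suppose that it does.

- If $i=0$, then $a\ge2$, and the last vertices of the samples contain a cycle of $2a$ heavy pairs.
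- If $i>0$, they contain a path of $2a$ heavy pairs whose two ends come from $\mathcal L$. Close it up through $v$, using the two corresponding paths of length $i$.

In either case, replace the heavy pairs one at a time by $j$-paths with new interior vertices. This is possible because fewer than $2k$ vertices have to be avoided at each step. The result is a cycle of length $2aj+2i=2k$, a contradiction.

By the Kővári–Sós–Turán theorem, a $K_{k,k}$-free bipartite graph with sides of size $M$ has $O(M^{2-1/k})$ edges. Taking expectations gives
$$p_v=O(M^{-1/k}+M^2/D)=O(D^{-1/(3k)}),$$
which proves the claim.

Only $O(nD^{k-1})$ walks of length $k$ are not paths. Hence all but $O(nD^{k-1/(3k)})$ walks of length $k$ are light paths. Put $f=T^{2s-k}1_U$. Then $0\le f\le1$ and $\sum_vf(v)\le|U|$. Counting light paths and other walks separately, we get
$$\langle1_U,T^kf\rangle=O\bigl(|U|^2D^{-k}+nD^{-1/(3k)}\bigr).$$
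The lemma follows from $D\ge n^{1/k}$. ∎

Write $e(U,U')$ for the number of ordered adjacent pairs in $U\times U'$.

**Proposition 10.** Let $m\ge2k+1$. There is a constant $C_0$ such that the following holds for $0<\eta\le1/2$ and $n\ge\exp(\eta^{-C_0})$. There are disjoint nonempty vertex sets, called *parts*, that cover all but at most $2\eta n$ vertices and for which the matrix
$$Q_{UU'}=\frac{e(U,U')}{D\sqrt{|U||U'|}}$$
satisfies
$$\operatorname{tr}Q^{2s}\le C_0,\qquad\operatorname{tr}Q^m\le\operatorname{tr}T^m+C_0\eta.$$

*Proof.* By Lemma 8, the number of eigenvalues of $T$ of absolute value greater than $\eta$ is at most some positive integer $R=O(\eta^{-2k})$. Let $\varphi_i$ be the corresponding orthonormal eigenvectors. Partition the vertices into cells according to the values of all the integers
$$\bigl\lfloor\sqrt{nR}\,\varphi_i(v)/\eta\bigr\rfloor.$$
Let $E$ be the orthogonal projection that averages over cells. Then $\|(I-E)\varphi_i\|_2\le\eta/\sqrt R$. Splitting $T$ into its large and small eigenvalues gives $\|(I-E)T\|_{\mathrm{op}}\le2\eta$, and hence $\|T-ETE\|_{\mathrm{op}}\le4\eta$. Since $m-1\ge2k$, telescoping and (H) give
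$$|\operatorname{tr}(ETE)^m-\operatorname{tr}T^m|=O(\eta).\tag{7}$$

Take as parts the cells of size at least $n^{1-\theta/2}$. At most $\eta n$ vertices satisfy $n\sum_i\varphi_i(v)^2>R/\eta$. The other vertices lie in at most $(2R\eta^{-3/2}+2)^R$ cells. So the number of uncovered vertices is at most
$$\eta n+(2R\eta^{-3/2}+2)^R\,n^{1-\theta/2},$$
which is at most $2\eta n$ if $C_0$ is large enough.

In the orthonormal basis $1_U/\sqrt{|U|}$ of the range of $E$, the operator $ETE$ has nonnegative entries, and $Q$ is a principal submatrix. Thus (7) gives the bound on $\operatorname{tr}Q^m$.

Let $E'$ be the projection onto the span of the indicators of the parts. Write $T=T_1+\dots+T_b$ according to the $C_{2k}$-free subgraphs. Every unit vector $\psi$ satisfies $\langle\psi,T_i\psi\rangle^{2s}\le\langle\psi,T_i^{2s}\psi\rangle$. Summing over an orthonormal eigenbasis of $E'T_iE'$ in the range of $E'$ gives
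$$\operatorname{tr}(E'T_iE')^{2s}\le\operatorname{tr}(E'T_i^{2s}E')=\sum_U\frac{\langle1_U,T_i^{2s}1_U\rangle}{|U|}.$$
By Lemma 9, each term is $O(|U|/n+n^{-\theta/2})$. There are at most $n^{\theta/2}$ parts, so the sum is $O(1)$. The triangle inequality now gives $\|Q\|_{S_{2s}}=O(1)$. ∎

## 4. The removal lemma and its consequences

*Proof of Theorem 2.*

*Step 1: bounding the degrees.* By Bondy–Simonovits, any $z$ vertices of $G$ span $O(z^{1+1/k})$ edges. Given a nonempty set $Z$, cover $V(G)$ by at most $2n/|Z|$ sets of size at most $|Z|$. Applying the bound to the union of each set with $Z$ shows that $O(n|Z|^{1/k})$ edges meet $Z$.

For $L\ge1$, only $O(n/L)$ vertices have degree greater than $D=\lceil Ln^{1/k}\rceil$. They meet $O(L^{-1/k}n^{1+1/k})$ edges. Take $L$ to be a sufficiently large constant times $\varepsilon^{-k}$, and delete these edges. At least half of the given $\ell$-cycles survive.

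The remaining graph, still called $G$, has maximum degree at most $D$. It has a family of at least $3\alpha nD$ edge-disjoint $\ell$-cycles, where
$$\alpha=\frac{\varepsilon}{12L}=\Theta(\varepsilon^{k+1}).$$

*Step 2: constructing a cyclic chain.* Apply Proposition 10 with a parameter $\eta\le\alpha/2$ to be chosen below. Discard the cycles that meet an uncovered vertex. There are at most $\alpha nD$ of them.

Next, while some part $U$ meets at least one but fewer than $\alpha D|U|$ of the remaining cycles, discard those cycles. Each part is treated at most once, so this discards at most $\alpha nD$ cycles in total. A nonempty family remains.

Let $H$ be its union, and let $\Omega$ be the set of parts that meet $H$. For $U\in\Omega$,
$$w(U):=\sum_{v\in U}\deg_H(v)\ge\alpha D|U|.$$
Define $P(U,U')=e_H(U,U')/w(U)$. This chain is reversible with respect to the measure proportional to $w$.

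Choose uniformly a remaining cycle, a starting vertex on it, and a direction. Each step around the cycle is then a uniformly random directed edge of $H$. Recording the parts visited shows that $P$ is $\ell$-cyclic.

The matrix $P$ is similar to the nonnegative matrix with entries
$$\frac{e_H(U,U')}{\sqrt{w(U)w(U')}}\le\alpha^{-1}Q_{UU'}.$$
Therefore
$$\operatorname{tr}P^{2s}\le K:=C_0\alpha^{-2s},\qquad\alpha^m\operatorname{tr}P^m\le\operatorname{tr}T^m+C_0\eta.\tag{8}$$

*Step 3: counting cycles.* Since $m-\ell$ is even and at least $k-2$, the integer $t=(m-\ell+2)/2$ is at least $s$. Hence $\operatorname{tr}P^{2t}\le K$, and Theorem 6(b) gives $\operatorname{tr}P^m\ge\beta>0$. If $m-\ell\ge k$, we instead use Theorem 6(a) with $t=(m-\ell)/2\ge s$, and obtain this bound with $\beta=K^{2-\ell}$.

In both cases $\beta$ is independent of $\eta$ and $n$. Choose
$$\eta=\min\left\{\frac\alpha2,\ \frac{\alpha^m\beta}{2C_0}\right\}.$$
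By (8), $G$ has at least $\alpha^m\beta D^m/2$ closed $m$-walks. Once $D^{-1/2}$ is less than a sufficiently small constant times $\alpha^m\beta$, Lemma 8 shows that at least half of them traverse multicolor $m$-cycles. The number of such cycles is then at least
$$\frac{\alpha^m\beta}{8m}\,n^{m/k}.$$

If $m-\ell\ge k$, each of $\alpha,\beta,\eta$ is at least a fixed power of $\varepsilon$. All the conditions on $n$ then hold for $n\ge\exp(\varepsilon^{-C})$, and we may take $\delta=\varepsilon^C$. ∎

*Proof of Theorem 1.* Take a maximal family of edge-disjoint triangles in a $C_{2k+1}$-free graph, and let $\nu$ be its size. By a random choice, there is a partition $V_1\cup V_2\cup V_3$ for which at least $2\nu/9$ of these triangles have one vertex in each class. Let $G$ be the union of those triangles.

Each bipartite graph $G[V_i,V_j]$ is $C_{2k}$-free. Otherwise, replacing one edge of a $2k$-cycle by the other two edges of its triangle would give a $C_{2k+1}$, since the new vertex lies in the third class.

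Apply Theorem 2 with $b=3$, $\ell=3$ and $m=2k+1$. Here $m-\ell=2k-2\ge k$, so for large $n$ we may take $\varepsilon=(\log n)^{-1/C}$. Since $G$ has no $C_{2k+1}$,
$$2\nu/9<n^{1+1/k}(\log n)^{-1/C}.$$
Deleting the $3\nu$ edges of the maximal family destroys all triangles.

Now let a hypergraph have girth greater than $2k+1$. Choose a triangle inside each hyperedge. These triangles are edge-disjoint, so it suffices to show that their union has no $C_{2k+1}$.

Suppose it has one, and consider the incidence graph between the vertices of this cycle and the hyperedges. At some vertex $v$, the two cycle edges come from different hyperedges $e,e'$. The rest of the cycle connects $e$ to $e'$ in the incidence graph without using $v$. So the incidence graph contains a cycle. This is a Berge cycle of length at most $2k+1$, a contradiction. ∎

*Proof of Corollary 4.* For part 1, place a copy of $F$ in each edge of the hypergraph from Theorem 3, with $r=v(F)$. A multicolor $C_4$ would give a Berge 4-cycle. The upper bound $O(n^{3/2})$ follows by selecting one edge from each copy of $F$.

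For part 2, number the edges of each copy of $F$ from $1$ to $e(F)$. The edges with a given number form a $C_{2k}$-free graph. Take one $C_\ell$ from each copy and apply Theorem 2 with $b=e(F)$. ∎

*Proof of Corollary 5.* Let the code have codimension $\rho$. Any $2k+1$ columns of a $\rho\times N$ parity-check matrix are linearly independent. Let $P$ be the walk on $\mathbb F_q^\rho$ that adds a uniformly random nonzero multiple $z$ of a uniformly random column.

Since $q\ge3$, there are nonzero scalars with $a_1+a_2+a_3=0$. Starting at a uniform point and taking the steps $a_1z,a_2z,a_3z$ shows that $P$ is 3-cyclic.

A closed walk of length at most $2k+1$ uses each of its columns at least twice, so it uses at most $k$ columns. Hence
$$\operatorname{tr}P^{2k}=O_{q,k}(q^\rho/N^k),\qquad\operatorname{tr}P^{2k+1}=O_{q,k}(q^\rho/N^{k+1}).$$
If $q^\rho/N^k$ were bounded along a sequence with $N\to\infty$, this would contradict Theorem 6(b) with $\ell=3$ and $t=k$. ∎

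## 5. Girth five in every uniformity

A solution of $\sum c_ia_i=0$ is *trivial* if, for each value, the coefficients of the variables taking that value sum to zero.

**Theorem 11.** Fix $J\ge2$. For all large $N$ there is a set $A\subseteq\{0,\dots,N\}$ with
$$|A|\ge\sqrt N\exp\bigl(-O_J(\sqrt{\log N})\bigr)$$
that has only trivial solutions to every equation $c_1a_1+\dots+c_4a_4=0$ with integer coefficients satisfying $|c_i|\le J$ and $\sum c_i=0$.

Such sets are the integer version of the $J$-fold Sidon sets of [11]. Following Ruzsa [14], we combine a parabola modulo a prime with Behrend's sphere construction [2]. The obstacle identified in [8] is that a product of coefficients may be a square modulo the prime without being a square in $\mathbb Z$. We overcome it by taking Behrend's digits from a subring of $\mathbb R$ that contains all the square roots we need.

*Proof.* Constants in this proof depend only on $J$.

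*Step 1: the ring.* Let $p_1,\dots,p_u$ be the primes up to $J$, and put
$$R=\mathbb Z[\sqrt{p_1},\dots,\sqrt{p_u}]\subset\mathbb R.$$
The $d=2^u$ products of distinct square roots form a $\mathbb Z$-basis. Write $\|x\|$ for the largest absolute value of a coordinate of $x$ in this basis. Then $\|xy\|=O(\|x\|\|y\|)$.

By the prime number theorem for arithmetic progressions, there is a prime $p\equiv1\pmod{8p_1\cdots p_u}$ with
$$\tfrac12\sqrt{N/(4J)}\le p\le\sqrt{N/(4J)}.$$
By quadratic reciprocity, each $p_i$ is a square modulo $p$. So there is a surjective ring homomorphism $\phi:R\to\mathbb F_p$.

If $0\ne x\in\ker\phi$, then $[R:xR]\ge p$. This index is the absolute value of the determinant of multiplication by $x$, which is $O(\|x\|^d)$. Thus, for a constant $c>0$,
$$0\ne x\in\ker\phi\quad\Longrightarrow\quad\|x\|\ge cp^{1/d}.\tag{9}$$

*Step 2: the sphere.* Let
$$\Gamma=\{0\}\cup\{\pm\sqrt{ij}:1\le i,j\le J\}\subset R.$$
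This set contains all integers of absolute value at most $J$. Choose a positive integer $B$ such that $\|\sum_{i=1}^4\gamma_ix_i\|\le B\max_i\|x_i\|$ for all $\gamma_i\in\Gamma$ and $x_i\in R$. Put
$$L=\lfloor\sqrt{\log p}\rfloor,\qquad M=\bigl\lfloor(cp^{1/d})^{1/L}/B\bigr\rfloor.$$
Let $\mathcal D\subset R$ consist of the $M^d$ elements whose coordinates lie in $\{0,\dots,M-1\}$.

For $\mathbf x=(x_0,\dots,x_{L-1})\in\mathcal D^L$, the element $\sum_jx_j^2\in R$ takes $O((LM^2)^d)$ values. Hence some subset $\Sigma\subseteq\mathcal D^L$ lies on a sphere in $\mathbb R^L$ and satisfies
$$|\Sigma|\ge\frac{M^{dL}}{O((LM^2)^d)}\ge p\exp\bigl(-O(\sqrt{\log p})\bigr).$$
Here we used $M^{dL}\ge c^dp/(2B)^{dL}$ and $M=\exp(O(\sqrt{\log p}))$.

Define $\psi(\mathbf x)=\phi\bigl(\sum_jx_j(BM)^j\bigr)$. We claim that for $\gamma_i\in\Gamma$ and $\mathbf x_i\in\Sigma$,
$$\sum_{i=1}^4\phi(\gamma_i)\psi(\mathbf x_i)=0\quad\Longrightarrow\quad\sum_{i=1}^4\gamma_i\mathbf x_i=\mathbf 0.\tag{10}$$
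Indeed, the entries $y_j$ of $\sum_i\gamma_i\mathbf x_i$ satisfy $\|y_j\|\le BM-1$. So $z=\sum_jy_j(BM)^j$ lies in $\ker\phi$ and has $\|z\|<(BM)^L\le cp^{1/d}$. By (9), $z=0$. A first nonzero $y_j$ would then have all its coordinates divisible by $BM$, which is impossible. This proves (10). In particular, $\psi$ is injective on $\Sigma$.

*Step 3: the parabola.* Represent residues by integers in $[0,p)$, and put
$$A=\{\,y+4Jp\,(y^2\bmod p):y\in\psi(\Sigma)\,\}.$$
Then $A\subseteq[0,4Jp^2)\subseteq[0,N]$ and $|A|=|\Sigma|$.

Consider a solution in $A$, coming from $y_i=\psi(\mathbf x_i)$. The integer $\sum c_iy_i$ is divisible by $4Jp$ and is smaller than $4Jp$ in absolute value, so it is zero. It follows that
$$\sum c_iy_i=\sum c_iy_i^2=0\quad\text{in }\mathbb F_p.\tag{11}$$
By (10), $\sum c_i\mathbf x_i=\mathbf 0$.

Ignore variables with coefficient zero. If exactly one coefficient is positive, or exactly one is negative, then one of the points is a convex combination of the others with positive weights. Since the points lie on a sphere, they are all equal, and the solution is trivial.

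In the remaining case, we can relabel so that
$$\alpha\mathbf x_1+\beta\mathbf x_2=\gamma\mathbf x_3+\delta\mathbf x_4,\qquad\alpha+\beta=\gamma+\delta,\tag{12}$$
with $\alpha,\beta,\gamma,\delta\in\{1,\dots,J\}$. The identity
$$(\alpha+\beta)(\alpha y_1^2+\beta y_2^2)-(\alpha y_1+\beta y_2)^2=\alpha\beta(y_1-y_2)^2$$
and (11) give $\alpha\beta(y_1-y_2)^2=\gamma\delta(y_3-y_4)^2$ in $\mathbb F_p$. Thus
$$\phi(\sqrt{\alpha\beta})(y_1-y_2)=\pm\phi(\sqrt{\gamma\delta})(y_3-y_4).$$
Applying (10) again, we obtain
$$\sqrt{\alpha\beta}\,(\mathbf x_1-\mathbf x_2)=\pm\sqrt{\gamma\delta}\,(\mathbf x_3-\mathbf x_4).\tag{13}$$

If $\mathbf x_1=\mathbf x_2$, then (12) and (13) force all four points to coincide. Otherwise the chords $\mathbf x_1\mathbf x_2$ and $\mathbf x_3\mathbf x_4$ are parallel by (13) and share a point by (12). So they lie on one line. A line meets a sphere in at most two points, and we may therefore assume $\mathbf x_1=\mathbf x_3$ and $\mathbf x_2=\mathbf x_4$. Then (12) gives $\alpha=\gamma$ and $\beta=\delta$. In both cases the solution is trivial. ∎

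*Proof of Theorem 3.* We use the standard construction from [11]. Take $A$ from Theorem 11 with $J=2^r$. On the vertex set $\{1,\dots,r\}\times\{0,\dots,(2^r+1)N\}$, take the hyperedges
$$e(x,a)=\{(i,\,x+2^ia):1\le i\le r\},\qquad 0\le x\le N,\quad a\in A.$$
There are $O_r(N)$ vertices and $(N+1)|A|$ hyperedges. It remains to check the girth.

Suppose $e(x_1,a_1),\dots,e(x_t,a_t)$ form a Berge cycle with $2\le t\le4$. Let the cycle vertex shared by edges $j$ and $j+1$ have first coordinate $i_j$. Consecutive indices $i_j$ differ, because a hyperedge has one vertex with each first coordinate. We also have
$$x_j+2^{i_j}a_j=x_{j+1}+2^{i_j}a_{j+1}.$$
Since the hyperedges are distinct, $a_j\ne a_{j+1}$. Summing around the cycle gives
$$\sum_{j=1}^t(2^{i_j}-2^{i_{j-1}})a_j=0.$$
The coefficients are nonzero, sum to zero, and have absolute value at most $J$. So the solution is trivial, and every value among the $a_j$ occurs at least twice.

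Since consecutive values differ, this forces $t=4$ and $a_1=a_3\ne a_2=a_4$. Triviality then gives $2^{i_1}+2^{i_3}=2^{i_2}+2^{i_4}$. Hence $i_1\in\{i_2,i_4\}$, a contradiction.

Taking $N$ to be a sufficiently small constant times $n$ and adding isolated vertices proves the theorem. ∎

## 6. Remaining questions

We do not know whether the logarithmic saving in Theorem 1 can be improved to a power of $n$, even for $k=2$. Removing the subpolynomial loss in Theorem 3 would prove the full Lazebnik–Verstraëte conjecture. The case $\ell=m=2k+1$ of Theorem 2 remains open for $k\ge3$.

## References

1. J. Balogh, C. Chen and S. English, On the Constructor-Blocker game, arXiv:2401.00386.
2. F. A. Behrend, On sets of integers which contain no three terms in arithmetical progression, *Proc. Natl. Acad. Sci. USA* 32 (1946), 331–332.
3. J. A. Bondy and M. Simonovits, Cycles of even length in graphs, *J. Combin. Theory Ser. B* 16 (1974), 97–105.
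4. D. Conlon, Combinatorial theorems relative to sparse sets, arXiv:2608.01525.
5. D. Conlon, J. Fox, B. Sudakov and Y. Zhao, The regularity method for graphs with few 4-cycles, *J. Lond. Math. Soc.* 104 (2021), 2376–2401.
6. D. Conlon, O. Janzer and J. Lee, More on the extremal number of subdivisions, *Combinatorica* 41 (2021).
7. L. Gishboliner, A. Shapira and Y. Wigderson, An efficient asymmetric removal lemma and its limitations, *Forum Math. Sigma* 13 (2025), e38.
8. K. Haymaker, M. Tait and C. Timmons, Hypergraphs of girth 5 and 6 and coding theory, arXiv:2404.01839.
9. A. Imolay, J. Karl, Z. L. Nagy and B. Váli, Multicolor Turán numbers, arXiv:2110.02367.
10. O. Janzer, Rainbow Turán number of even cycles, repeated patterns and blow-ups of cycles, *Israel J. Math.* 253 (2023).
11. F. Lazebnik and J. Verstraëte, On hypergraphs of girth five, *Electron. J. Combin.* 10 (2003), R25.
12. D. Mubayi and J. Solymosi, Many pentagons in triple systems, *Mathematika* 72 (2026), e70059.
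13. A. Pascadi, The sparse regularity method with Schatten norms and entropy (2026).
14. I. Z. Ruzsa, Solving a linear equation in a set of integers I, *Acta Arith.* 65 (1993), 259–282.
15. I. Z. Ruzsa and E. Szemerédi, Triple systems with no six points carrying three triangles, *Colloq. Math. Soc. János Bolyai* 18 (1978), 939–945.
16. B. Szegedy, Limits of kernel operators and the spectral regularity lemma, *European J. Combin.* 32 (2011).
17. C. Timmons and J. Verstraëte, A counterexample to sparse removal, arXiv:1312.2994.
18. L. Zhang, B. Guo, Q. Liu, J. Hu, M. Ma and Y. Hong, Pentagon supersaturation beyond the Mubayi–Solymosi bound, arXiv:2612.07047.
19. N. Zhang, The sparse regularity method for graphs with few even-cycle homomorphisms, arXiv:2610.35421.
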